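\documentclass[12pt]{article}

\usepackage{amsmath,amsfonts,amssymb}

\newenvironment{demo}[1][Proof]{\noindent{\sl #1}. \ }{\hfill$\Box$\bigskip}

\newtheorem{stheorem}{Theorem}[subsection]
\newtheorem{sdefin}[stheorem]{Definition}
\newtheorem{sprop}[stheorem]{Proposition}
\newtheorem{slemma}[stheorem]{Lemma}
\newtheorem{scor}[stheorem]{Corollary}

\numberwithin{equation}{section}

\def\half{\frac{1}{2}}
\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\R{\mathbb{R}}
\def\D{\mathbb{D}}
\def\ep{\varepsilon}
\def\omb{\overline\omega}
\def\cF{{\cal F}}
\def\cL{{\cal L}}
\def\cQ{{\cal Q}}
\def\cC{{\cal C}}
\def\cT{{\cal T}}
\def\cK{{\cal K}}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Backward Stochastic Differential Equations on Manifolds with a Strictly Convex Function}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\centerline{\small\bf Abstract}
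\begin{center}
\begin{minipage}[c]{330pt}
{\small Blache solved BSDEs with a Lipschitz drift on small domains of a manifold with a connection, and on regular geodesic balls. We prove that a solution exists on every compact connected sublevel set of a strictly convex function, whatever its size, the connection and the terminal value. Drifts of quadratic growth are also treated. For a vanishing drift the result was conjectured by Darling. Uniqueness fails in this generality; we prove it under $p$-convex geometry.}
\end{minipage}
\end{center}

\section{Introduction}

\subsection{Setting of the problem}

Fix $T>0$, a Brownian motion $W$ in $\R^{d_w}$ and its augmented natural filtration $(\cF_t)_{0\le t\le T}$. Let $M$ be a manifold of dimension $n$ with a smooth torsion-free connection $\Gamma$. Given an $\cF_T$-measurable variable $U$ in $M$, we study the backward stochastic differential equation (BSDE) which reads, in local coordinates,
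$$(M+D)\quad\left\{\begin{array}{l}
dX_t=Z_t\,dW_t+\left(-\half\Gamma(X_t)(Z_t,Z_t)+f(t,X_t,Z_t)\right)dt\\
X_T=U.\end{array}\right.$$
Here $z$ is a matrix whose columns $z_1,\dots,z_{d_w}$ are tangent vectors at $x$, and $\Gamma(x)(z,z)=\sum_{i,j,k}\Gamma_{jk}(x)z_i^jz_i^k$.

For $f=0$ the solutions are the martingales with terminal value $U$. Kendall \cite{K90} characterized their uniqueness by {\it convex geometry}: the square of the domain carries a nonnegative convex function vanishing exactly on the diagonal. Existence was proved under hypotheses of this kind by Kendall \cite{K90}, Picard \cite{Pic}, Darling \cite{Dar} and Arnaudon \cite{Arn}. Blache \cite{B1,B2} introduced the drift. Theorem 1.3.1 of \cite{B2} gives existence and uniqueness for Lipschitz drifts on a sublevel set of a strictly convex function, provided that this set is small, or lies in a regular geodesic ball and the connection is that of Levi-Civita. These existence proofs rest on stability estimates which also imply uniqueness.

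Darling conjectured (\cite{Dar}, Conjecture 7.2) that the function on the square is superfluous for the existence of martingales, so that a strictly convex function on the domain itself (which he also takes convex in a chart) should suffice. Xing and \v Zitkovi\'c \cite{XZ} proved this for Markovian terminal values with H\"older regularity, as part of a theory of quadratic systems with a Lyapunov function. Outside the Markovian case, the results known to us for quadratic systems need smallness \cite{Tev,HR} or a particular structure \cite{JZ}. The closest work is that of Wang \cite{Wang}, who obtains existence without uniqueness, for all bounded terminal values, for an explicit two-parameter family of systems in $\R^2$ driven by a scalar Brownian motion.

In this article we remove the restrictions on size and curvature from the existence theorem of \cite{B2}. Section \ref{s2} contains estimates. Section \ref{s3} is about uniqueness, and Section \ref{s4}, the main one, about existence. Section \ref{s5} applies the result to martingales and to quadratic systems in $\R^n$.

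\subsection{Notations and hypotheses}

We write $\E_\rho$ for the conditional expectation given $\cF_\rho$. An auxiliary Riemannian metric gives a distance $\delta$ and a norm $\|z\|_r$; in coordinates, $|x|$, $\|z\|$ and $(\cdot|\cdot)$ are Euclidean. The constant $C$ may change from line to line.

Let $\chi$ be a smooth function on an open subset of $M$. We always suppose that $\omb=\{\chi\le c\}$ is compact, connected and not a single point. Nothing is assumed about uniqueness of geodesics. A solution in $\omb$ is a pair $(X,Z)$ satisfying $(M+D)$, with $X$ continuous, adapted and $\omb$-valued, and $\E\int_0^T\|Z\|_r^2dt<\infty$.

The drift $f(t,x,z)\in T_xM$, $x\in\omb$, is random and progressively measurable. We call it {\it Lipschitz} if, in a chart around each point of $\omb$, there is a constant $L$ such that $|f(t,x,0)|\le L$ and
\begin{equation}\label{lip}
|f(t,x,z)-f(t,x',z')|\le L\big((1+\|z\|+\|z'\|)|x-x'|+\|z-z'\|\big).
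\end{equation}
We call it {\it quadratic} if the same holds with \eqref{lip} weakened to
\begin{equation}\label{quad}
\begin{split}
|f(t,x,z)-f(t,x',z')|\le{}& L(1+\|z\|^2+\|z'\|^2)|x-x'|\\
&+L(1+\|z\|+\|z'\|)\|z-z'\|.
\end{split}
\end{equation}
Neither notion depends on the charts. The drifts of \cite{B2} are Lipschitz, by Proposition 2.2.1 there. As in \cite{B2}, $f$ is said to point outward if
$$(H)\qquad D\chi(x)f(t,x,z)\ge0\quad\hbox{whenever }\chi(x)=c.$$
By It\^o's formula, the drift of $\chi(X)$ along a solution is $\cL\chi(t,X,Z)$, where
$$\cL\chi(t,x,z)=\half\sum_i\Hess\chi(x)\langle z_i,z_i\rangle+D\chi(x)f(t,x,z).$$
For quadratic drifts we use a Lyapunov condition in the spirit of \cite{XZ}: for some constants $a>0$ and $L$,
\begin{equation}\label{lya}
\cL\chi\ge a\|z\|_r^2-L\ \hbox{ on }\omb,\qquad \cL\chi\ge0\ \hbox{ on }\{\chi=c\}.
\end{equation}
It holds if $\Hess\chi$ is positive definite on $\omb$ and $f$ is Lipschitz and satisfies $(H)$.

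\begin{sdefin}
The set $\omb$ has $p$-convex geometry, for an even integer $p\ge2$, if there is a function $\Psi$, smooth near $\omb\times\omb$, such that $\Hess\Psi\ge0$ for the product connection and $\delta^p/C\le\Psi\le C\delta^p$ on $\omb\times\omb$.
\end{sdefin}

\subsection{The main result}

\begin{stheorem}\label{main}
Let $U$ be any $\cF_T$-measurable random variable in $\omb$.

(i) If $\Hess\chi$ is positive definite on $\omb$, and $f$ is Lipschitz and satisfies $(H)$, then $(M+D)$ has a solution in $\omb$.

(ii) More generally, $(M+D)$ has a solution in $\omb$ whenever $f$ is quadratic and \eqref{lya} holds.

(iii) In case (i), the solution is unique if $\omb$ has $p$-convex geometry for some $p$.
\end{stheorem}

Small domains (\cite{Em}, Lemma (4.59)) and regular geodesic balls \cite{K91} have $p$-convex geometry, so (i) and (iii) contain the main theorem of \cite{B2}. Two examples show the limits of the statement. Uniqueness can fail in (i), even if $f=0$ and geodesics are unique (Subsection \ref{nonuniq}). Existence can fail if $\Hess\chi$ degenerates on the boundary (Subsection \ref{hemi}). We leave open whether (iii) holds under convex geometry alone.

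\section{Preliminary estimates}\label{s2}

In Sections \ref{s2} to \ref{s4}, apart from the two examples, $f$ is quadratic and \eqref{lya} holds.

\subsection{A global chart}

\begin{slemma}
There is a chart around $\omb$ in which $\omb$ is the closed unit ball $B$ of $\R^n$ and $\chi$ is an increasing affine function of $|x|^2$.
\end{slemma}

\begin{demo}
Letting $z$ grow in \eqref{lya}, we see that every critical point of $\chi$ in $\omb$ is a nondegenerate local minimum. None lies on $\{\chi=c\}$, since it would be isolated in $\omb$. Their basins for the descending gradient flow are open in $\omb$ and partition it. So there is exactly one, say $o$.

Morse's lemma gives coordinates $x$ near $o$ with $\chi=\chi(o)+|x|^2$. Choose a vector field $V$ near $\omb$, equal to $\sum x^i\partial_i$ near $o$, with $D\chi(V)=2(\chi-\chi(o))$, and let $\varphi_s$ be its flow. The map $m\mapsto e^sx(\varphi_{-s}m)$ does not depend on $s$ for $s$ large. It extends the coordinates to a neighbourhood of $\omb$, preserves the formula for $\chi$, and maps $\omb$ onto a ball. It remains to rescale.
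\end{demo}

From now on we use this chart. Put $g=-\half\Gamma(x)(z,z)+f$ on $B$, and $g(t,x,z)=g(t,x/|x|,z)/|x|$ for $|x|>1$. The equation becomes
\begin{equation}\label{eq}
dX_t=Z_t\,dW_t+g(t,X_t,Z_t)\,dt .
\end{equation}
After changing $L$ and $a\in(0,1]$, the function $g$ satisfies \eqref{quad} on all of $\R^n$, and
\begin{equation}\label{growth}
|g(t,x,z)|\le L(1+\|z\|^2),
\end{equation}
\begin{equation}\label{lya2}
\|z\|^2+2(x|g(t,x,z))\ge
\begin{cases}a\|z\|^2-L&\hbox{for all }x,\\ 0&\hbox{for }|x|\ge1.\end{cases}
\end{equation}

\subsection{A priori bounds}

Let $\sigma\le\tau\le T$ be stopping times. A {\it solution on} $[\sigma,\tau]$ is a continuous adapted $B$-valued process $X$ satisfying \eqref{eq} there, with
$$A_t=\int_\sigma^t(1+\|Z_s\|^2)\,ds$$
finite. Its terminal value $X_\tau$ is then called {\it attainable on} $[\sigma,\tau]$. Solutions can be concatenated, and pasted along countable $\cF_\sigma$-measurable partitions. Two solutions are {\it $\ep$-close} on an interval if $|X-X'|\le\ep$ and $\E\int\|Z-Z'\|^2dt\le\ep^2$ on it.

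\begin{slemma}\label{apriori}
(i) A bounded process which satisfies \eqref{eq} and ends in $B$ stays in $B$.

(ii) Every solution satisfies, for all stopping times $\rho\in[\sigma,\tau]$,
\begin{equation}\label{bmo}
\E_\rho(A_\tau-A_\rho)\le C_0:=T+1+(1+LT)/a .
\end{equation}
\end{slemma}

\begin{demo}
The drift of $|X|^2$ is the left side of \eqref{lya2}. So $((|X|^2-1)^+)^3$ is a bounded local submartingale ending at $0$, which gives (i). The first bound in \eqref{lya2} and localization give (ii).
\end{demo}

\begin{slemma}\label{limit}
Let $\rho_k\ge\sigma$ be stopping times increasing to $\tau$, and $X^k$ a solution on $[\sigma,\rho_k]$. Suppose that $X^{k+1}$ and $X^k$ are $C2^{-k}$-close on $[\sigma,\rho_k]$. Then there is a solution $X$ on $[\sigma,\tau]$ with $|X_{\rho_k}-X^k_{\rho_k}|\le2C2^{-k}$.
\end{slemma}

\begin{demo}
On each $[\sigma,\rho_k]$, the $X^l$ converge uniformly and the $Z^l$ in $L^2$. By \eqref{quad} the drifts converge in $L^1$, so the limit is a solution. By \eqref{bmo}, $\E\int_\sigma^\tau\|Z\|^2dt\le C_0$. Both integrals in \eqref{eq} therefore converge at $\tau$, and they define $X_\tau$.
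\end{demo}

\subsection{Perturbation of a solution}

The next proof combines the fixed point argument of \cite{Tev} with exponential weights as in \cite{EKH}. Let $\bar X$ be a $B$-valued process on $[\sigma,\tau]$ with
\begin{equation}\label{approx}
d\bar X_t=\bar Z_t\,dW_t+\big(g(t,\bar X_t,\bar Z_t)-h_t\big)dt,
\end{equation}
and suppose that $\bar A_t=\int_\sigma^t(1+\|\bar Z\|^2)ds$ satisfies \eqref{bmo}.

\begin{sprop}\label{pert}
There are $\lambda\ge1$ and $\ep_0\in(0,1)$, depending only on $L$ and $C_0$, with the following property. Put $w=e^{\lambda\bar A}$, and let $\xi$ be $B$-valued and $\cF_\tau$-measurable, with
$$w_\tau|\xi-\bar X_\tau|+\int_\sigma^\tau w|h|\,dt\le\ep\le\ep_0\quad a.s.$$
Then there is a solution $X$ on $[\sigma,\tau]$, $10\ep$-close to $\bar X$, with $X_\tau=\xi$ and
\begin{equation}\label{stab}
|X_\sigma-\bar X_\sigma|^2\le\E_\sigma\Big(w_\tau^2|\xi-\bar X_\tau|^2+\int_\sigma^\tau w|h|\,dt\Big).
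\end{equation}
\end{sprop}

\begin{demo}
Put $b^2=1+\|\bar Z\|^2$. For a process $u\ge0$, let $[u]=\sup_\rho\|\E_\rho\int_\rho^\tau u\,dt\|_\infty$. We use the Banach space of pairs $(y,v)$, with $y$ continuous adapted and $v$ progressive, normed by $\|\sup w|y|\|_\infty+[w^2\|v\|^2]^{1/2}$.

Consider first the linear equation $dY=V\,dW+H\,dt$, $Y_\tau=\zeta$, solved by $Y_t=\E_t(\zeta-\int_t^\tau H\,ds)$. Put
$$\alpha=\|w_\tau\zeta\|_\infty+\sup_\rho\Big\|w_\rho\,\E_\rho\int_\rho^\tau|H|\,dt\Big\|_\infty,\qquad\beta=[w|H|].$$
Then $w|Y|\le\alpha$. The drift of $w^2|Y|^2$ is
\begin{equation}\label{itow}
w^2\big(2\lambda b^2|Y|^2+\|V\|^2+2(Y|H)\big),
\end{equation}
so $[w^2\|V\|^2]\le\alpha^2+2\alpha\beta$.

Let $G_t(y,v)=g(t,\bar X_t+y,\bar Z_t+v)-g(t,\bar X_t,\bar Z_t)$. Map $(y,v)$ to the solution $(Y,V)$ for $\zeta=\xi-\bar X_\tau$ and $H=G(y,v)+h$. The image of $0$ has norm at most $5\ep$. Take two pairs of norm at most $R\le1/2$, at distance $\Delta$. The difference of their images corresponds to $\zeta=0$ and
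$$|H|\le C(b^2+\|v\|^2+\|v'\|^2)|y-y'|+C(b+\|v\|+\|v'\|)\|v-v'\|.$$
We have $[b^2]\le C_0$, and $w_\rho^k\int_\rho^\tau b^2w^{-k}dt\le1/\lambda$ for $k=1,2$. With the Cauchy--Schwarz inequality this gives $\beta\le C\Delta$ and $\alpha\le C(\lambda^{-1/2}+R)\Delta$, where $C$ depends only on $L$ and $C_0$. For $\lambda$ large and $R$ small, the map is thus $\half$-Lipschitz on the ball of radius $R$. With $\ep_0=R/10$, it has a fixed point $(Y,V)$ of norm at most $10\ep$. The process $X=\bar X+Y$ satisfies \eqref{eq}, and stays in $B$ by Lemma \ref{apriori}.

Finally, if $\lambda$ is large and $R$ is small enough,
$$2|Y||G(Y,V)|\le C\big(b^2|Y|^2+b|Y|\|V\|+|Y|\|V\|^2\big)\le2\lambda b^2|Y|^2+\|V\|^2 .$$
Since $2w|Y|\le1$, \eqref{itow} shows that $w^2|Y|^2+\int_\sigma^\cdot w|h|\,dt$ is a bounded submartingale. This gives \eqref{stab}.
\end{demo}

\begin{scor}\label{steer}
Let $\xi$ be $B$-valued and $\cF_\tau$-measurable.

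(i) If $X$ is a solution on $[\sigma,\tau]$, $\ep\le\ep_0$ and $|\xi-X_\tau|\le\ep e^{-\lambda A_\tau}$, then $\xi$ is attained by a solution which is $10\ep$-close to $X$.

(ii) There is a constant $r>0$ such that $\xi$ is attainable whenever $\tau\le\sigma+r$ and $|\xi-y|\le2r$ for some point $y\in B$.
\end{scor}

\begin{demo}
For (i), take $\bar X=X$. For (ii), take $\bar X=y$ and $h_t=g(t,y,0)$.
\end{demo}

\subsection{A two-point boundary value problem}

Let $\cQ$ be the set of maps $q:\R^n\times\R^n\to\R^n$ which satisfy \eqref{quad}, \eqref{growth} and \eqref{lya2} with the same constants as $g$, a vector $v$ replacing the matrix $z$. It is convex, contains $0$, and is compact for locally uniform convergence. For $q\in\cQ$ we consider curves $\gamma:[0,1]\to\R^n$ with
\begin{equation}\label{ode}
\gamma''=2q(\gamma,\gamma').
\end{equation}
If $q(x,v)=-\half\Gamma(x)(v,v)$, these are the geodesics. The following argument is Hartman's \cite{Har}.

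\begin{slemma}\label{bvp}
There is $C_2\ge1$ such that, for all $q\in\cQ$, every solution of \eqref{ode} with endpoints in $B$ stays in $B$ and satisfies $|\gamma'|\le C_2$. Any two points of $B$ are joined by such a solution.
\end{slemma}

\begin{demo}
Let $\phi=|\gamma|^2$. By \eqref{lya2}, $\phi''\ge0$ where $\phi\ge1$, so $\phi\le1$. Also $\phi''\ge2a|\gamma'|^2-2L$, so $|\gamma''|\le k\phi''+C$ with $k=L/a$. Apply Taylor's formula with integral remainder to $\gamma$ and $\phi$, between $u$ and $u\pm\half$. It gives $|\gamma'|\le C-k\phi'$ on $[0,\half]$ and $|\gamma'|\le C+k\phi'$ on $[\half,1]$. Hence $\int_0^1|\gamma'|\le C$. The derivative of $\log(1+|\gamma'|^2)$ is at most $4L|\gamma'|$ in absolute value, so $|\gamma'|\le C_2$.

These bounds hold for all the maps $sq\in\cQ$, $0\le s\le1$. The Leray--Schauder theorem in $C^1$ then gives existence.
\end{demo}

In particular the set $\cC$ of pairs $(q,\gamma)\in\cQ\times C^1([0,1];B)$ satisfying \eqref{ode} is a compact metric space. We put $\|q\|_*=\sup\{|q(x,v)|:|x|\le1,\ |v|\le C_2\}$.

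\section{Uniqueness}\label{s3}

\subsection{Domains with $p$-convex geometry}

As in \cite{B2}, we build an exponential submartingale. The new point is that a small perturbation of $\Psi$ makes the required exponential moment arbitrarily small.

\bigskip
\begin{demo}[Proof of Theorem \ref{main} (iii)]
Let $X,X'$ be two solutions with terminal value $U$. Put $d=|X-X'|$, $\Delta=\|Z-Z'\|$ and $S^2=1+\|Z\|^2+\|Z'\|^2$.

In the variables $(x-x',x')$, the function $\Psi$ vanishes to order $p$ on the diagonal. By Taylor's formula its derivatives in these two variables are $O(|x-x'|^{p-1})$ and $O(|x-x'|^p)$ respectively. Since $\Psi$ is convex and $f$ is Lipschitz, the drift of $\Psi(X,X')$ is at least $-C(d^pS+d^{p-1}\Delta)$. By \eqref{quad}, the drift of $d^p$ is at least
$$d^{p-2}\Delta^2-Cd^{p-1}(dS^2+S\Delta)\ge\half d^{p-2}\Delta^2-Cd^pS^2 .$$
Let $\Phi=\Psi(X,X')+\ep d^p$. Young's inequality and $d^p\le C\Phi$ show that the drift of $\Phi$ is at least $-(C_\ep+C\ep S^2)\Phi$, with $C$ independent of $\ep$. Therefore
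$$\Phi_t\exp\int_0^t(C_\ep+C\ep S^2)\,ds$$
is a nonnegative local submartingale ending at $0$. By \eqref{bmo} and the energy inequalities \cite{Kaz}, $\E(\int_0^TS^2dt)^k\le k!(2C_0)^k$ for all $k$. So for small $\ep$ this process is dominated by an integrable variable, and it vanishes.
\end{demo}

\subsection{A domain without uniqueness}\label{nonuniq}

Kendall \cite{K92} showed that uniqueness of geodesics does not imply convex geometry. Here is an example which also carries a strictly convex function.

Let $M=\R\times\mathbb C$, with coordinates $(u,y)$. Choose a smooth compactly supported $G_0:\mathbb C\to\mathbb C$ equal to $y/2$ near $0$, and a real $\vartheta$ larger than its Lipschitz constant. Put $G(y)=G_0(y)+i\vartheta y$, and let $\Gamma^y_{uu}=2G(y)$ be the only nonzero Christoffel symbol. For $\chi=ku^2+|y|^2$,
$$\Hess\chi=\big(2k-4\,{\rm Re}(\bar yG_0(y))\big)du^2+2|dy|^2,$$
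which is positive definite for large $k$.

Geodesics satisfy $u''=0$ and $y''=-2u'^2G(y)$; they exist between any two points by Lemma \ref{bvp}. Two geodesics with the same endpoints have the same $u$. If $\eta$ is the difference of their $y$ components, then $\int\bar\eta\eta''$ is real. Taking imaginary parts gives $u'^2\int|\eta|^2=0$, so $\eta=0$ (if $u'=0$, use $\eta''=0$). The same computation excludes conjugate points. Thus the standing assumptions of \cite{B2} hold on every sublevel set of $\chi$.

Now let $u_t=\pi(\P(W^1_T>0|\cF_t)-\half)$ and $y_t=\ep\cos(u_t)e^{-i\vartheta\langle u\rangle_t}$. For small $\ep$, It\^o's formula shows that $y+\int G(y)\,d\langle u\rangle$ is a local martingale. So $(u,y)$ and $(u,0)$ are distinct bounded martingales on $M$, and both end at $(u_T,0)$.

\section{Existence}\label{s4}

We prove Theorem \ref{main} (ii), which contains (i). Since uniqueness can fail, there is no stability estimate with which to pass to the limit in the terminal value. We proceed in three steps.

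\medskip
\noindent 1. Show that an attainable terminal value can be replaced by any other one outside an event of small probability, on which it is left unchanged.

\noindent 2. Given suitable random sets $K_t$, construct a solution which reaches $U$ with high probability, and otherwise stops in some $K_t$.

\noindent 3. Find sets $K_t$ in which the starting points of such solutions are dense, and concatenate.

\medskip
The scheme of the last step (a fixed family of random sets, small corrections, and finitely many restarts) appears in Wang's proof \cite{Wang}. That proof uses coordinates in which all solutions are martingales under equivalent measures, together with a descent on the size of invariant rectangles. Neither is available here, and the first two steps replace them.

We use two standard facts from \cite{DM}. A product measurable subset of $\Omega\times S$ with nonempty sections, $S$ compact metric, has a measurable selection when the $\sigma$-field on $\Omega$ is complete. In a Brownian filtration, where martingales are continuous, any stopping time $\tau>\sigma$ is the limit of a strictly increasing sequence of stopping times $s_k$ with $s_0=\sigma$, and $\cF_\tau=\bigvee_k\cF_{s_k}$.

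\subsection{Changing the terminal value}

\begin{sprop}\label{two}
Let $\xi_0$ be attainable on $[\sigma,\tau]$, let $\xi_1$ be $B$-valued and $\cF_\tau$-measurable, and let $0<\ep<1$. There is an attainable $\xi$ with $\xi\in\{\xi_0,\xi_1\}$ a.s. and $\P(\xi\ne\xi_1)\le\ep$.
\end{sprop}

On $\{\sigma=\tau\}\in\cF_\sigma$ we take $\xi=\xi_1$. Conditioning on the complement, we may suppose $\sigma<\tau$, and we fix $s_k\uparrow\tau$ as above. We shall move the terminal value along a random curve from $\xi_0$ to $\xi_1$, and then push it to the endpoints of that curve. For a Lipschitz drift, the curve is a geodesic.

Choose constants $r_k\ge1$ with $\P(r_k^2(s_{k+1}-s_k)<1)\le2^{-k}$, and put $R_t=r_k$ on $[s_k,s_{k+1})$. By the Borel--Cantelli lemma, $\int_\sigma^\tau R_t^2dt=\infty$. Let $v\otimes e_1$ be the matrix with first column $v$ and other columns zero. Then
$$q_t(x,v)=R_t^{-2}\,g(t,x,R_t\,v\otimes e_1)$$
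is a progressive process in $\cQ$. As $\cQ$ is compact, there is almost surely a $q\in\cQ$ with
\begin{equation}\label{cluster}
\int_\sigma^\tau R_t^2\,1_{\{\|q_t-q\|_*<\eta\}}\,dt=\infty\quad\hbox{for all }\eta>0.
\end{equation}
By Lemma \ref{bvp} and measurable selection, there is an $\cF_\tau$-measurable pair $(q,\gamma)\in\cC$ satisfying \eqref{cluster}, with $\gamma(0)=\xi_0$ and $\gamma(1)=\xi_1$. An $\cF_\tau$-measurable $\theta\in[0,1]$ is called {\it admissible} if $\gamma(\theta)$ is attainable. Thus $0$ is admissible.

\begin{slemma}\label{push}
The infimum $m$ of $\E(1-\theta)$ over admissible $\theta$ is zero.
\end{slemma}

\begin{demo}
Let $X$ attain $\gamma(\theta)$. By Corollary \ref{steer} (i),
$$\theta'=\theta+\ep_0C_2^{-1}e^{-\lambda A_\tau}(1-\theta)$$
is admissible. If $m>0$, then $\P(A_\tau>2C_0/m)\le m/2$ by \eqref{bmo}. Hence
$$\E\big(e^{-\lambda A_\tau}(1-\theta)\big)\ge\frac m2e^{-2\lambda C_0/m}.$$
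So $\E(1-\theta)$ can always be lowered by a fixed amount, which is impossible.
\end{demo}

Put $V(\theta)=\E(\theta(1-\theta))$. The next lemma lowers $V$ by acting so close to $\tau$ that the earlier part of the solution hardly changes.

\begin{slemma}\label{split}
There is a constant $\kappa>0$ with the following property. Let $X$ attain $\gamma(\theta)$, let $m$ be an integer and $\ep>0$. Then some solution $X'$, $\ep$-close to $X$ on $[\sigma,s_m]$, attains $\gamma(\theta')$ with
$$\E\theta'\ge\E\theta-\ep,\qquad V(\theta')\le V(\theta)-\frac{\kappa^2}2V(\theta)^2+\ep .$$
\end{slemma}

\begin{demo}
Let $s=s_l$ with $l\ge m$. All limits are in probability, as $l\to\infty$. Choose $\cF_s$-measurable $(\hat q,\hat\gamma)\in\cC$ and $\hat\theta\in[0,1]$ converging to $(q,\gamma)$ and $\theta$. Choose $\eta=\eta_l\le1$ tending to $0$ so slowly that $\P(\|\hat q-q\|_*<\eta/2)\to1$. Let $\kappa\le1/C_2$ and $\ell=\kappa\hat\theta(1-\hat\theta)$.

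Let $N_t$ be $\int_s^tR_u1_{\{\|q_u-\hat q\|_*<\eta\}}dW^1_u$, stopped as soon as $N^2$ or $\langle N\rangle$ reaches $\ell^2$. It is a bounded martingale on $[s,\tau]$, and $dN=RI\,dW^1$ with $I\in\{0,1\}$. By \eqref{cluster}, the stopping does occur when $\|\hat q-q\|_*<\eta/2$. Therefore
\begin{equation}\label{var}
2\E N_\tau^2=\E\big(N_\tau^2+\langle N\rangle_\tau\big)\ge\E\ell^2-o(1)\ge\kappa^2V(\theta)^2-o(1).
\end{equation}
Put $\bar X=\hat\gamma(\hat\theta+N)$ and $v=\hat\gamma'(\hat\theta+N)$. By It\^o's formula and \eqref{ode}, $\bar X$ satisfies \eqref{approx} with
$$\bar Z=RI\,v\otimes e_1,\qquad h_t=I_tR_t^2\,(q_t-\hat q)(\bar X_t,v_t)+(1-I_t)\,g(t,\bar X_t,0).$$
In particular
\begin{equation}\label{small}
\bar A_t\le t-s+C_2^2\kappa^2\le C_0,\qquad\int_s^t|h|\,du\le\eta\kappa^2+L(t-s).
\end{equation}

Both $X_s$ and $\bar X_s$ tend to $\gamma(\theta)$. So $\Omega_1=\{|X_s-\bar X_s|\le\kappa\}\in\cF_s$ has probability tending to $1$. On $\Omega_1$, let
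$$\rho=\inf\{t\ge s:|X_t-X_s|\ge\kappa\}\wedge(s+\kappa)\wedge\tau .$$
If $\rho=\tau$, let $\theta^*$ be the point of $[0,1]$ nearest to $\theta+N_\tau$, and $\zeta=\gamma(\theta^*)$. If $\rho<\tau$, let $\theta^*=\theta$ and $\zeta=X_\rho$. In both cases $|\zeta-X_\rho|\le C_2\kappa$, so $|\zeta-\bar X_\rho|\le(2+2C_2)\kappa$. With \eqref{small}, this lets us fix $\kappa$, independently of $X$, $\theta$ and $l$, so that Proposition \ref{pert} applies on $[s,\rho]$. It gives, on $\Omega_1$, a solution $Y$ on $[s,\rho]$ with $Y_\rho=\zeta$.

By continuity of $X$, the probability that $\rho=\tau$ tends to $1$. Hence $\theta^*-(\hat\theta+N_\tau)\to0$ and $\zeta-\bar X_\rho\to0$. By \eqref{stab} and \eqref{small}, $Y_s-\bar X_s\to0$, and so $Y_s-X_s\to0$. Let $\Omega_2\in\cF_s$ be the part of $\Omega_1$ where
$$|Y_s-X_s|\le\min(\ep_0,\ep/10)\,e^{-\lambda A_s},$$
$A$ being the process attached to $X$. Since $A_s\le A_\tau<\infty$, we have $\P(\Omega_2)\to1$.

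After time $s$, define $X'$ as follows. On $\Omega_2$ it follows $Y$ until $\rho$, and then $X$ if $\rho<\tau$. Off $\Omega_2$ it follows $X$. Corollary \ref{steer} (i) extends $X'$ to $[\sigma,s]$, where it is $\ep$-close to $X$. Its terminal value is $\gamma(\theta')$, with $\theta'=\theta^*$ on $\Omega_2$ and $\theta'=\theta$ elsewhere. Since $\theta'-(\hat\theta+N_\tau)\to0$ and $\E_sN_\tau=0$, we get $\E\theta'\to\E\theta$ and $V(\theta')=V(\theta)-\E N_\tau^2+o(1)$. By \eqref{var}, it suffices to take $l$ large.
\end{demo}

\begin{demo}[Proof of Proposition \ref{two}]
By Lemma \ref{push}, some solution $X^0$ attains $\gamma(\theta_0)$ with $\E(1-\theta_0)\le\ep/2$. Given $X^k$ attaining $\gamma(\theta_k)$, choose $m_k>m_{k-1}$ such that $\rho_k=s_{m_k}$ satisfies $\E|X^k_{\rho_k}-\gamma(\theta_k)|\le2^{-k}$. Lemma \ref{split}, with $m_k$ and $2^{-k-2}\ep$, gives $X^{k+1}$ and $\theta_{k+1}$. Then $\E(1-\theta_k)\le\ep$ for all $k$, and $\sum V(\theta_k)^2<\infty$.

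Lemma \ref{limit} gives a solution $X$ on $[\sigma,\tau]$ with $X_{\rho_k}-\gamma(\theta_k)\to0$ in probability. So $\gamma(\theta_k)\to X_\tau$. As $\theta_k(1-\theta_k)\to0$ in probability, $X_\tau\in\{\xi_0,\xi_1\}$. On $\{X_\tau\ne\xi_1\}$ we must have $\theta_k\to0$ in probability, so this event has probability at most $\ep$.
\end{demo}

\subsection{Solutions stopped in random sets}

Let $\D$ be the set of dyadic multiples of $T$ in $[0,T)$, and $r$ the constant of Corollary \ref{steer} (ii). For a path $x:\D\to B$, let $\nu(x)$ be the supremum of the integers $m$ for which there are $u_1<t_1\le u_2<\dots\le u_m<t_m$ in $\D$ with $|x_{t_i}-x_{u_i}|>r$ for all $i$. The function $\nu$ is lower semicontinuous for pointwise convergence.

Every solution $X$ on an interval $[0,\rho]$, kept constant after $\rho$, satisfies
\begin{equation}\label{osc}
\E\nu(X)\le C_3:=(16r^{-2}+4Lr^{-1})C_0 .
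\end{equation}
Indeed, $\nu(X)$ is at most the number of successive times at which $X$ has moved by $r/2$. During each such move, the martingale part or the finite variation part of $X$ moves by at least $r/4$. Summing squares in the first case and absolute values in the second, we get \eqref{osc} from \eqref{growth} and \eqref{bmo}.

\begin{sdefin}
A family is a collection $K=(K_t)_{t\in\D}$ of nonempty random compact subsets of $B$, with $\dist(x,K_t)$ $\cF_t$-measurable for all $x$. We always put $K_T=\{U\}$.

The family is regular if there is a random variable $\Lambda$, with $\E\Lambda\le C_3$, such that almost surely some path $x$ satisfies $x_t\in K_t$ for all $t\in\D$ and $\nu(x)\le\Lambda$. This path need not be adapted or measurable.

A partial solution for $K$ from $t\in\D$ is a solution on $[t,\rho]$, where $\rho$ is a stopping time with values in $\D\cup\{T\}$ and $X_\rho\in K_\rho$.
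\end{sdefin}

\begin{sprop}\label{partial}
If $K$ is regular and $0<\ep<1$, there is a partial solution for $K$ from $0$ with $\P(\rho<T)\le\ep$.
\end{sprop}

\begin{demo}
{\it First step: a subdivision.} Let $(y_j)_{j\ge0}$ run periodically through a finite $r$-net of $B$. Define stopping times by $\tau_0=0$ and
$$\tau_{j+1}=\inf\{t\in\D:t>\tau_j,\ \dist(y_j,K_t)>2r\}\wedge(\tau_j+r)\wedge T .$$
We claim that almost surely $\tau_j=T$ for large $j$. Fix a sample point and a path $x$ in $K$ with $\nu(x)<\infty$, and let $u=\lim\tau_j$. On a short enough open interval on either side of $u$, the path $x$ has diameter at most $r$. So on each side some point of the net stays within $2r$ of $K_t$. If $\tau_j<u$ for all $j$, the point on the left gives $\tau_{j+1}\ge u$ for some $j$, a contradiction. So $\tau_j=u$ for large $j$. If $u<T$, the point on the right gives $\tau_{j+1}>u$ for some $j$, again a contradiction.

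Fix $J$ with $\P(\tau_J<T)\le\ep/4$. As $\cF_0$ is trivial, $\tau_J>0$ a.s.

{\it Second step: backward induction.} For a stopping time $\tau$, define on $\{\tau>0\}$
$$K_{\tau-}=\Big\{x\in B:\liminf_{t\in\D,\ t<\tau,\ t\to\tau}\dist(x,K_t)=0\Big\}.$$
This is a nonempty compact set with $\cF_\tau$-measurable graph. A solution ending at a stopping time $\rho>0$ is said to {\it fail} on the event $F=\{\rho<T\}\cup\{X_\rho\ne U\}\in\cF_\rho$. For $j=J,\dots,0$, we construct a solution starting at time $\tau_j$ such that
$$X_\rho\in K_{\rho-}\ \hbox{ on }F,\qquad\P(F)\le\frac\ep4+(J-j)\frac\ep{4J}.$$
For $j=J$, take $\rho=\tau_J$. The value is $U$ if $\tau_J=T$, and a selection of $K_{\tau_J-}$ otherwise.

Suppose the construction is done for $j+1$, and let $\xi_1$ be the initial value of that solution. On $\{\tau_j<\tau_{j+1}\}$, the definition of $\tau_{j+1}$ allows us to select $\xi_0\in K_{\tau_{j+1}-}$ with $|\xi_0-y_j|\le2r$. On $\{\tau_j=\tau_{j+1}\}$, let $\xi_0=\xi_1$. By Corollary \ref{steer} (ii), $\xi_0$ is attainable on $[\tau_j,\tau_{j+1}]$. Proposition \ref{two} gives a solution on this interval ending at $\xi\in\{\xi_0,\xi_1\}$, with $\P(\xi\ne\xi_1)\le\ep/(4J)$. Where $\xi=\xi_1$ we continue with the solution already built, and elsewhere we stop. This completes the induction.

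We now have a solution $X$ on $[0,\rho]$ with $\P(F)\le\ep/2$ and $X_\rho\in K_{\rho-}$ on $F$.

{\it Third step: stopping at a dyadic time.} Call $t\in\D$ {\it favourable} if
$$t<\rho,\qquad\P(F|\cF_t)>\half,\qquad\dist(X_t,K_t)\le\ep_0e^{-\lambda A_t}.$$
This is an event of $\cF_t$. On $F$, as $t\uparrow\rho$, we have $\P(F|\cF_t)\to1$ and $X_t\to X_\rho\in K_{\rho-}$, while $A_t$ stays bounded. So favourable times accumulate at $\rho$ on $F$.

Take stopping times $s_k<\rho$ increasing to $\rho$. Choose finite sets $\D_k\subset\D$ such that, with probability at least $1-2^{-k}$, either $F$ does not occur or $\D_k\cap(s_k,\rho)$ contains a favourable time. The random set $\bigcup_k\D_k\cap(s_k,\rho)$ is finite on every $[0,u]$ with $u<\rho$. Let $\rho'$ be its first favourable time, and $\rho'=\rho$ if there is none. This is a stopping time.

Almost surely on $F$ we have $\rho'<\rho$. So either $\rho'$ is favourable, or $\rho'=T$ and $X_T=U$. Doob's inequality gives $\P(\rho'<T)\le2\P(F)\le\ep$. Finally, Corollary \ref{steer} (i) on $[0,\rho']$ replaces $X_{\rho'}$ by a nearest point of $K_{\rho'}$.
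\end{demo}

\subsection{An invariant family and the end of the proof}

Let $K$ be regular. A partial solution for $K$ from $t$ is called {\it good} if $\P(\rho=T|\cF_t)\ge\half$. Let $I_t$ be the set of the initial values of good partial solutions from $t$. It is stable under pasting along countable $\cF_t$-measurable partitions.

By Proposition \ref{partial} there are partial solutions $X^k$ from $0$ with $\P(\rho_k<T)\le2^{-k}$. Put $\Omega_{k,t}=\{\P(\rho_k=T|\cF_t)\ge\half\}$; on this event $\rho_k>t$. By Doob's inequality and the Borel--Cantelli lemma, almost surely $\bigcap_{t\in\D}\Omega_{k,t}$ occurs for all large $k$. Pasting the $X^k$ shows that $I_t$ is nonempty, and that $X^k_t$ agrees on $\Omega_{k,t}$ with an element of $I_t$.

Take a sequence $(\xi_i)$ in $I_t$ which is dense for the $L^1$ norm. Let $(\cT K)_t$ be the closure of $\{\xi_i:i\ge1\}$, taken at each sample point. Every element of $I_t$ lies a.s. in $(\cT K)_t$. So this set does not depend on the sequence, and $K\subset K'$ implies $\cT K\subset\cT K'$. Moreover, if $x$ and $\eta>0$ are $\cF_t$-measurable, pasting along the first $i$ with $|\xi_i-x|\le\eta$ gives
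\begin{equation}\label{dense}
\hbox{some }\xi\in I_t\hbox{ with }|\xi-x|\le\eta\hbox{ on }\{x\in(\cT K)_t\}.
\end{equation}

\begin{slemma}\label{fixed}
There is a regular family with $\cT K=K$.
\end{slemma}

\begin{demo}
If $K$ is regular, so is $\cT K$. Indeed, almost surely the whole path $X^k$ above lies in $\cT K$ for all large $k$. We take $\Lambda=\liminf\nu(X^k)$ and use \eqref{osc} with Fatou's lemma.

The intersection $K$ of a decreasing sequence of regular families $K^k$ is regular. Indeed, let $\Lambda=\liminf\Lambda_k$, so that $\E\Lambda\le C_3$. At a given sample point, extract a subsequence along which $\Lambda_k\to\Lambda$ and the corresponding paths converge pointwise on $\D$. The limit $x$ lies in $K$, and $\nu(x)\le\Lambda$.

Let $\cK$ be the class of regular families with $\cT K\subset K$. It contains the constant family $B$. By the above and monotonicity, it is stable under $\cT$ and under intersections of decreasing sequences. Let $(t_i,x_i)$ be an enumeration of the product of $\D$ with a countable dense subset of $B$, and put
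$$\mu(K)=\sum_i2^{-i}\,\E\dist(x_i,K_{t_i}).$$
This quantity is bounded, and increases strictly when $K$ is strictly reduced. Starting from $K^1=B$, choose $K^{k+1}\subset K^k$ in $\cK$ such that $\mu(K^{k+1})\ge\mu(K')-1/k$ for all $K'\subset K^k$ in $\cK$. Let $K=\bigcap K^k$. Then $\cT K\in\cK$ and $\cT K\subset K\subset K^k$, so $\mu(\cT K)\le\mu(K)+1/k$ for all $k$. Hence $\cT K=K$.
\end{demo}

\begin{demo}[Proof of Theorem \ref{main} (ii)]
Take $K$ from Lemma \ref{fixed}. Start with $\rho_0=0$ and a point of $K_0$. Suppose that $X^k$ is a partial solution on $[0,\rho_k]$, with attached process $A^k$. On each event $\{\rho_k=t\}$, $t\in\D$, we have $X^k_t\in(\cT K)_t$. By \eqref{dense} there is a good partial solution from $t$ whose initial value is within $2^{-k}\ep_0e^{-\lambda A^k_t}$ of $X^k_t$ on this event.

By Corollary \ref{steer} (i), modify $X^k$ so that it ends at these initial values on $\{\rho_k<T\}$, and still at $U$ on $\{\rho_k=T\}$. Concatenating gives a partial solution $X^{k+1}$ on $[0,\rho_{k+1}]$. It is $10\cdot2^{-k}$-close to $X^k$ on $[0,\rho_k]$, and $\P(\rho_{k+1}<T)\le\half\P(\rho_k<T)$.

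Almost surely $\rho_k=T$ and $X^k_T=U$ for large $k$. Lemma \ref{limit} therefore gives a solution on $[0,T]$ with $X_T=U$. By \eqref{bmo}, $Z$ is square integrable.
\end{demo}

\subsection{The closed hemisphere}\label{hemi}

Let $\omb$ be the closed upper hemisphere of the unit sphere in $\R^3$, with $\chi=-x_3$ and $f=0$. The Hessian of $\chi$ is $x_3$ times the metric, so it degenerates only on the boundary. It is known that uniqueness fails here \cite{B2}. We show that existence, with $Z$ square integrable, fails too.

Let $S\ge1$ be an $\cF_{T/2}$-measurable integer with $\E S=\infty$, and $v$ a unit vector field tangent to the parallels. On $[T/2,T]$, starting from a point of height $\half$, solve
$$dX_t=\sqrt{2S/T}\,v(X_t)\,dW^1_t-(S/T)X_t\,dt .$$
This is a martingale on the sphere with quadratic variation $S$. Its height decreases to $\half e^{-S/2}$. Let $U=X_T$, and suppose that $(X',Z')$ is a solution in $\omb$. The height of $X'$ is a supermartingale, so it is at least $\half e^{-S/2}$ on $[T/2,T]$. On each event $\{S=m\}$, both processes thus lie in a regular geodesic ball, and they coincide by uniqueness in such balls \cite{K90}. Hence $\E\int_0^T\|Z'\|_r^2dt\ge\E S=\infty$, a contradiction.

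\section{Applications}\label{s5}

\subsection{The martingale case}

With $f=0$, Theorem \ref{main} (i) gives the statement conjectured by Darling for smooth connections, with no convexity required in a chart.

\begin{scor}
If $\Hess\chi$ is positive definite on $\omb$, every $\cF_T$-measurable variable in $\omb$ is the terminal value of a martingale in $\omb$.
\end{scor}

For instance, a complete connected noncompact Riemannian manifold of positive sectional curvature has a smooth strictly convex exhaustion function \cite{GW}. On such a manifold, every bounded $\cF_T$-measurable variable is therefore the terminal value of a bounded martingale.

\subsection{Quadratic systems in $\R^n$}

Take $M=\R^n$ with the flat connection, and denote by $z^i$ the rows of $z$. Under conditions of the following type, solutions were constructed in \cite{BF,XZ} for Markovian data. The systems of \cite{Wang} satisfy them, with the vectors $\pm e_1,\pm e_2$.

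\begin{scor}
Let $f$ be quadratic on every ball. Suppose that

(a) on every ball, $|f^i|\le C\big(1+|z^i|\,\|z\|+\sum_{j<i}|z^j|^2\big)$ for all $i$, with $C$ depending on the ball;

(b) there are vectors $a_1,\dots,a_m$ which positively span $\R^n$, and a constant $C'$, such that $(a_k|f)\ge-C'(1+|{}^tz\,a_k|\,\|z\|)$ for all $k$.

\noindent Then $(M+D)$ has a bounded solution for every bounded $\cF_T$-measurable $U$.
\end{scor}

\begin{demo}
The set $\Pi=\{x:(a_k|x)\le|a_k|\,\|U\|_\infty+C'T\hbox{ for all }k\}$ is compact. Multiply $f$ by a smooth cutoff $\psi(x)\in[0,1]$, equal to $1$ on $\Pi$ and to $0$ for $|x|\ge R$. Conditions (a) and (b) are preserved.

We use the function of Bensoussan and Frehse \cite{BF}. Let $\chi_{n+1}=0$, $\chi_i=\exp(\cosh(\alpha_ix^i)+\chi_{i+1})$ and $\chi=\chi_1$; this function is convex and proper. Put $P_i=\chi_1\cdots\chi_i$, $c_i=\cosh(\alpha_ix^i)$, $s_i=\sinh(\alpha_ix^i)$, $u_{n+1}=0$ and $u_i=\alpha_is_iz^i+\chi_{i+1}u_{i+1}$. Then
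$$\cL\chi=\sum_iP_i\Big(\half\alpha_i^2c_i|z^i|^2+\half|u_i|^2+\alpha_is_i\psi f^i\Big).$$
Since $P_i\alpha_i|s_i||z^i|\le P_i|u_i|+P_{i+1}|u_{i+1}|$, condition (a) and Young's inequality give, for $|x|\le R$ and some constant $L$,
$$\cL\chi\ge\sum_j|z^j|^2\Big(\half\alpha_j^2P_j-2C^2\sum_iP_i-C\sum_{i>j}P_i\alpha_ic_i\Big)-L .$$
For $i\le j$ we have $P_i\le P_j$. For $i>j$, both $P_i/P_j$ and $\alpha_ic_i$ are bounded in terms of $R$ and $\alpha_{j+1},\dots,\alpha_n$. Choosing $\alpha_n,\dots,\alpha_1$ successively large, we get $\cL\chi\ge\|z\|^2-L$ for $|x|\le R$, and $\cL\chi\ge\|z\|^2$ for $|x|\ge R$. So \eqref{lya} holds on a large sublevel set, and Theorem \ref{main} (ii) gives a bounded solution for the drift $\psi f$.

By \eqref{bmo}, $\int Z\,dW$ is a BMO martingale. By (b), the drift of $(a_k|X)$ is at least $-C'-({}^tZa_k|\beta)$ for a process $\beta$ with $|\beta|\le C'\|Z\|$. Girsanov's theorem for BMO martingales \cite{Kaz} makes $(a_k|X_t)+C't$ a bounded submartingale under an equivalent probability. So $X$ stays in $\Pi$, where $\psi=1$.
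\end{demo}

\begin{thebibliography}{99}

\bibitem{Arn} M.~Arnaudon. Differentiable and analytic families of continuous martingales in manifolds with connection. {\it Probab. Theory Related Fields}, 108:219--257, 1997.

\bibitem{BF} A.~Bensoussan and J.~Frehse. Smooth solutions of systems of quasilinear parabolic equations. {\it ESAIM Control Optim. Calc. Var.}, 8:169--193, 2002.

\bibitem{B1} F.~Blache. Backward stochastic differential equations on manifolds. {\it Probab. Theory Related Fields}, 132:391--437, 2005.

\bibitem{B2} F.~Blache. Backward stochastic differential equations on manifolds II. {\it Probab. Theory Related Fields}, 136:234--262, 2006. arXiv:math/0512145.

\bibitem{Dar} R.~W.~R. Darling. Constructing Gamma-martingales with prescribed limit, using backwards SDE. {\it Ann. Probab.}, 23:1234--1261, 1995.

\bibitem{DM} C.~Dellacherie and P.-A. Meyer. {\it Probabilities and Potential}. North-Holland, 1978.

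\bibitem{EKH} N.~El~Karoui and S.-J. Huang. A general result of existence and uniqueness of backward stochastic differential equations. In {\it Backward Stochastic Differential Equations}, Pitman Res. Notes Math. 364, 1997.

\bibitem{Em} M.~Emery. {\it Stochastic Calculus in Manifolds}. Springer, 1989.

\bibitem{GW} R.~E. Greene and H.~Wu. $C^\infty$ convex functions and manifolds of positive curvature. {\it Acta Math.}, 137:209--245, 1976.

\bibitem{HR} J.~Harter and A.~Richou. A stability approach for solving multidimensional quadratic BSDEs. {\it Electron. J. Probab.}, 24, 2019.

\bibitem{Har} P.~Hartman. On boundary value problems for systems of ordinary, nonlinear, second order differential equations. {\it Trans. Amer. Math. Soc.}, 96:493--509, 1960.

\bibitem{JZ} J.~Jackson and G.~\v Zitkovi\'c. Existence and uniqueness for non-Markovian triangular quadratic BSDEs. {\it SIAM J. Control Optim.}, 60, 2022.

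\bibitem{Kaz} N.~Kazamaki. {\it Continuous Exponential Martingales and BMO}. Lecture Notes in Math. 1579, Springer, 1994.

\bibitem{K90} W.~S. Kendall. Probability, convexity, and harmonic maps with small image I: uniqueness and fine existence. {\it Proc. London Math. Soc.}, 61:371--406, 1990.

\bibitem{K91} W.~S. Kendall. Convexity and the hemisphere. {\it J. London Math. Soc.}, 43:567--576, 1991.

\bibitem{K92} W.~S. Kendall. The Propeller: a counterexample to a conjectured criterion for the existence of certain convex functions. {\it J. London Math. Soc.}, 46:364--374, 1992.

\bibitem{Pic} J.~Picard. Barycentres et martingales sur une vari\'et\'e. {\it Ann. Inst. H. Poincar\'e Probab. Statist.}, 30:647--702, 1994.

\bibitem{Tev} R.~Tevzadze. Solvability of backward stochastic differential equations with quadratic growth. {\it Stochastic Process. Appl.}, 118:503--515, 2008.

\bibitem{Wang} S.~Wang. Universal existence and generic uniqueness for quadratic BSDE systems in a two-player stochastic differential game. arXiv:2609.29762, 2026.

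\bibitem{XZ} H.~Xing and G.~\v Zitkovi\'c. A class of globally solvable Markovian quadratic BSDE systems and applications. {\it Ann. Probab.}, 46:491--550, 2018.

\end{thebibliography}

\end{document}
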